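# Null infinity and polyhomogeneity from hyperboloidal data, without shear or corner conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chruściel and Łęski proved that polyhomogeneous hyperboloidal data for semilinear wave equations and wave maps give polyhomogeneous solutions. We prove the corresponding theorem for the vacuum Einstein equations in every space dimension $n\ge3$. The data may be large, may have any conformal infinity, and may decay at any positive rate. No shear-free or corner condition is needed. In $3+1$ dimensions this answers a question of Andersson and Chruściel, and identifies the shear as the coefficient of $r^{-1}\log r$ in the Bondi expansion. We also extend the two main theorems of Chruściel and Łęski to slowly decaying data.

## 1. Introduction

### 1.1 Previous results

Chruściel and Łęski [CŁ, Theorems 1.1 and 1.2], building on [CL], studied the Cauchy problem on a hyperboloid in $\mathbb R^{1+n}$. They treated wave maps and the equation $\Box f=F(f)$, where $F$ vanishes to order $\ell>1+2/(n-1)$. Their data are polyhomogeneous, of size $O(r^{-(n-1)/2})$, with integer or half-integer exponents. They proved that the solution is polyhomogeneous at null infinity $\mathscr I$ without corner conditions, as a first step towards the Einstein equations.

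For the Einstein equations, the best results known to me are the following.

- Smoothly compactifiable hyperboloidal data develop a smooth piece of $\mathscr I$. This is due to Friedrich [F] for $n=3$. See [AnC] for higher odd $n$.
- Andersson and Chruściel [AC1, AC2, AC3] showed that generic data obtained by the conformal method are only polyhomogeneous. They called the existence of a conformal completion for the development of such data "the most important unsolved mathematical problem of the present theory" [AC1]. For shear-free data they conjectured expansions in $r^{-j}\log^i r$. Sufficiency of the shear-free condition is still presented as open in [AILS].
- Chruściel [C] reports joint work with Lengard giving a conformal completion for large classes of weighted Sobolev data. Polyhomogeneity is left open there.
- Chruściel and Wafo [CW] treat quasilinear systems that include the Einstein–Maxwell equations. They propagate weighted Sobolev regularity for $n\ge6$ and polyhomogeneity for $n\ge8$.
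- For $n=3$, polyhomogeneity is known in other settings: small asymptotically Euclidean data [HV], and scattering data near spacelike infinity [KK]. Related existence theorems concern characteristic data [LZ] and small perturbations of the Milne spacetime [WY].

### 1.2 Notation

Let $(S,\gamma_0)$ be a closed Riemannian manifold of dimension $m=n-1$, with points $\theta$ and Levi-Civita connection $D$. For $y_0<1$ put
$$\mathcal U=\{0<x\le y\le y_0\}\times S,\qquad \Sigma=\{x=y\}.$$
We also use the variables $t,s,\zeta,r,u$ given by
$$x=e^{-s-t},\quad y=e^{t-s},\quad \zeta=x/y,\quad r=1/x,\quad u=y/2,$$
and the vector fields
$$X=x\partial_x=-\tfrac12(\partial_t+\partial_s),\qquad Y=y\partial_y=\tfrac12(\partial_t-\partial_s).$$
The reference metric is
$$g_0=x^{-2}(dx\,dy+\gamma_0)=-2\,du\,dr+r^2\gamma_0=e^{2t}(-dt^2+ds^2+e^{2s}\gamma_0).$$
The *Milne components* of a tensor are its components in the $g_0$-orthonormal frame $e_0=e^{-t}\partial_t$, $e_1=e^{-t}\partial_s$, $e_A$, where the $e_A$ are tangent to $S$. We regard them as tensors on $(S,\gamma_0)$ depending on $(t,s)$.

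Let $\mathcal B$ be the space of functions, or sections of a bundle over $S$, that are bounded together with all their derivatives by $X,Y,D$. **Throughout, $O(w)$ denotes an element of $w\mathcal B$.** On $\Sigma$ the derivatives used are $x\partial_x$ and $D$.

Call $z^p\log^jz$ *admissible* if $p>0$ or $p=j=0$. For real $N\ge0$, let $\mathcal E_N$ consist of the finite sums of terms
$$\text{(I)}\ \ \zeta^p\log^j\!\zeta\;\,y^b\log^k\!y\;\,c(\theta),\qquad \text{(II)}\ \ \zeta^p\log^j\!\zeta\;\,y^Nc(y,\theta),\qquad\text{(III)}\ \ x^Nc(x,y,\theta),$$
with admissible monomials and $c\in\mathcal B$. Each $\mathcal E_N$ is an algebra closed under $X,Y,D$. These spaces decrease with $N$, and
$$\mathcal E_0=\mathcal B,\qquad x^\epsilon\mathcal E_N\subset\mathcal E_{N+\epsilon}.$$

Put $\mathcal A=\bigcap_N\mathcal E_N$. We call $f$ *polyhomogeneous* if $f\in x^{c}\mathcal A$ for some $c\in\mathbb R$. It has *exponents in* a subgroup $\Lambda\subset\mathbb R$ if, after absorbing $x^c$, all exponents $p,b$ can be taken in $\Lambda$.

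This is a joint expansion at $\{x=0\}$ and at the corner $\{x=y=0\}$. On $\{y\ge y_1>0\}$ it gives the usual expansion
$$f\sim\sum x^p\log^jx\;f_{pj}(y,\theta)$$
with smooth coefficients. On $\Sigma$, polyhomogeneity has its usual meaning. From now on, $\Lambda$ is a subgroup of $\mathbb R$ containing $1$ and $m/2$.

### 1.3 New results

We use the convention $K=\frac12\mathcal L_{\mathbf n}h$, where $\mathbf n$ is the future unit normal.

**Theorem 1.** *Let $n\ge3$. Let $(h,K)$ be a smooth solution of the vacuum constraint equations on $(0,x_0)\times S$. Suppose that for some $a>0$, in the coordinates $(x,\theta)$,*
$$x^2h=dx^2+\gamma_0+O(x^a),\qquad x^2(K-h)=O(x^a).\tag{1}$$
*Fix $\mu,\nu>0$ with $\mu+\nu<\min(a,1)$.*

*(a) For some $y_0>0$, the data near $x=0$ have a globally hyperbolic vacuum development containing $\mathcal U$. On $\mathcal U$ the Milne components of $g-g_0$ are $O(x^\mu y^\nu)$.*

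*(b) There are Bondi coordinates $(\hat x,\hat y,\hat\theta)$, asymptotic to $(x,y,\theta)$, in which*
$$\hat x^2g=e^{2\beta}d\hat x\,d\hat y+W\,d\hat y^2+\gamma_{AB}(d\hat\theta^A-U^Ad\hat y)(d\hat\theta^B-U^Bd\hat y),\qquad\det\gamma=\det\gamma_0.\tag{2}$$
*Locally uniformly in $\hat y\in(0,y_0)$,*
$$\beta,\ \gamma-\gamma_0=O(\hat x^\mu),\qquad U=O(\hat x^{\mu+1/2}),\qquad W=O(\hat x^{\mu+1}).$$
*Thus $\hat x^2g$ extends as a continuous Lorentzian metric to the null boundary $\mathscr I=\{\hat x=0\}\cong(0,y_0)\times S$.*

*(c) If the data are polyhomogeneous with exponents in $\Lambda$, then so are the components of $g$ in the coordinates $(x,y,\theta)$ on $\mathcal U$. The functions $\beta,W,U,\gamma$ are then polyhomogeneous at $\mathscr I$, with exponents in $\Lambda$.*

The data of [AC3] satisfy (1) in a suitable collar. For $n=3$ and integer exponents, (c) gives the conjectured expansions in $r^{-j}\log^ir$, and it does so without the shear-free hypothesis. The next theorem describes the effect of the shear.

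**Theorem 2.** *Suppose that, for some $\epsilon>0$,*
$$x^2h=dx^2+\gamma_0+x\,h_1(\theta)+O(x^{1+\epsilon}),\qquad x^2(K-h)=x\,K_1(\theta)+O(x^{1+\epsilon}).$$
*Define the shear $\sigma$ to be the trace-free part of $(K_1+\frac12h_1)|_{TS}$. Apply Theorem 1 with $\mu=3/4$ and $\nu=1/8$. Then, after decreasing $\epsilon$, we have $\beta,U,W=O(\hat x^{1+\epsilon})$ and*
$$\gamma=\gamma_0+\hat x\,C(\hat y,\hat\theta)+O(\hat x^{1+\epsilon})+\begin{cases}\sigma\,\hat x\log(\hat y/\hat x),&n=3,\\0,&n\ge4,\end{cases}$$
*with $C$ smooth. So the completion (2) is $C^1$ if and only if $n\ge4$ or $\sigma=0$.*

Andersson and Chruściel showed that nonzero shear rules out a polyhomogeneous completion whose coefficients are smooth up to the boundary of the initial surface [AC1, AC2]. This is consistent with Theorem 2, since $\sigma\hat x\log\hat y$ is singular exactly at that cut.

For the third theorem, let $T,R$ be the time and radius in $\mathbb R^{1+n}$. Put $x=1/(T+R)$ and $y=T-R$, so that $\Sigma$ is the end of the unit hyperboloid.

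**Theorem 3.** *Let $n\ge2$, and consider one of the following problems.*

*(i) The equation $\Box v=F(v)$, where $F$ is smooth and vanishes at $0$ to integer order $\ell>1+2/m$. Let $a>1/(\ell-1)$.*

*(ii) The wave map equation for $f=\exp_{f_0(\theta)}v$, where $f_0$ is any smooth map from $S^{n-1}$ to the target. Let $a>0$.*

*Suppose that $v=O(x^a)$ and $\partial_Tv=O(x^{a-1})$ on $\Sigma$.*

*(a) A solution exists on $\mathcal U$ for some $y_0>0$. If the data are polyhomogeneous with exponents in $\Lambda$, then so is $v$.*

*(b) Suppose that the data are polyhomogeneous, that $v=O(x^{m/2})$ and $\partial_Tv=O(x^{m/2-1+\epsilon})$ on $\Sigma$, and that $f_0$ is constant in case (ii). Then $v=O(x^{m/2})$ on $\mathcal U$.*

*(c) For $n=3$ the threshold in (i) is sharp: existence can fail for every $a\in(0,1/(\ell-1))$.*

Together with ordinary local existence on the compact part of the hyperboloid, (a) and (b) contain Theorems 1.1 and 1.2 of [CŁ]. As in [CŁ], all our results are local in retarded time. The endpoint $a=1/(\ell-1)$ is not treated.

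**Method and credit.** In the Milne frame all nonlinear terms of the Einstein equations are perturbations. The linearised reduced equations have modes that obstruct slow decay, but the gauge condition eliminates them. What remains is a triangular system of damped transport equations, with a loss of derivatives.

The use of the gauge condition to improve metric components follows [LR]. The Milne frame is analogous to the edge-b frame in [H]. We absorb the derivative loss by interpolating with a growing high-order energy, as in [FRS]. Expansions come from repeated integration in the two null directions, as in [CŁ].

## 2. A class of quasilinear wave systems

Let $V=(V_1,\dots,V_J)$ be a $(t,s)$-dependent section of a direct sum of Euclidean bundles with metric connections over $S$. Write $j^kV$ for its derivatives by $\partial_t,\partial_s,D$ of order at most $k$. Put
$$E=(\partial_t,\ \partial_s,\ e^{-s}D),\qquad\Phi=(V,EV).$$

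A *small term* is an expression
$$\mathcal R=\Psi(\theta,w,x^\epsilon j^kV).$$
Here $\epsilon>0$, and $w$ is a finite list of monomials $x^py^q$ with $p\ge\epsilon$ and $q\ge0$. The function $\Psi$ is smooth near $S\times\{0\}$ and vanishes on $S\times\{0\}$. We say *small in $\Phi$* if the last argument is $x^\epsilon\Phi$.

One may decrease $\epsilon$ by adding a power of $x$ to $w$. Small terms are closed under sums and differentiation. They are also closed under multiplication by derivatives of $V$: write $\Psi=\sum\xi_i\Psi_i$, where the $\xi_i$ are the small arguments, and split a small power of $x$ off $\xi_i$. Since $e^{-s}=(xy)^{1/2}$, the term $e^{-s}DV$ is small. We fix one $\epsilon\le1/2$ that serves for all the small terms in the equations below.

Consider the system
$$(\eta^{\alpha\lambda}+\mathcal R^{\alpha\lambda})E_\alpha E_\lambda V=L\Phi+\mathcal R,\qquad\eta=\operatorname{diag}(-1,1,\dots,1).\tag{3}$$
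We assume that the principal part is scalar, that $\mathcal R^{\alpha\lambda}=\mathcal R^{\lambda\alpha}$ and $\mathcal R$ are small in $\Phi$, and that $L$ is constant. Here and below, *constant* means parallel on $S$ and independent of $(t,s)$.

We solve (3) on
$$\mathcal D_\tau=\{0\le t\le\tau,\ s\ge s_*(t)\}\times S,\qquad s_*(t)=s_0+t+1-e^{-\epsilon t}.$$
The set $\mathcal D_\infty$ contains $\mathcal U$ with $y_0=e^{-s_0-1}$. On $\mathcal D_\tau$,
$$x^\epsilon\le e^{-\epsilon s_0}e^{-2\epsilon t},\qquad\text{while}\qquad\dot s_*-1=\epsilon e^{-\epsilon t}.\tag{4}$$
Hence, if $\Phi$ is bounded and $s_0$ is large, the lateral boundary is a spacelike future boundary for (3).

**Proposition 4.** *Prescribe data $V,\partial_tV=O(x^\epsilon)$ on $\Sigma$. Suppose that, for all large $s_0$ and all $\tau$, every smooth solution of (3) on $\mathcal D_\tau$ with these data and with $\|V\|_{C^2}\le1$ also satisfies a fixed system*
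$$P_j(X,Y)V_j=\sum_{i<j}Q_{ji}(X,Y)V_i+\mathcal R_j,\qquad j=1,\dots,J.\tag{5}$$
*Here the $\mathcal R_j$ are small terms of any order, and the $Q_{ji}$ are polynomials with constant coefficients. Each $P_j$ is a product of factors $X-\kappa$ or $Y+\kappa$, with every $\kappa>0$. Then the following hold.*

*(a) For large $s_0$ the solution exists on $\mathcal D_\infty$ and lies in $\mathcal B$.*

*(b) If the data are polyhomogeneous, then $V\in\mathcal A$ on $\mathcal U$.*

*(c) In case (b), let $v_j=\omega_jV_j$ for monomials $\omega_j$ in $x,y$, and rewrite (3) and (5) for $v$. Suppose that the roots of the conjugated operators $\omega_jP_j\omega_j^{-1}$ lie in $\Lambda$. Suppose also that the Taylor expansions of the equations have coefficients $x^py^qc(\theta)$ with $p,q\in\Lambda$. If the data for $v$ have exponents in $\Lambda$, then so does $v$.*

### Proof of (a)

Solve (3) for $\partial_t^2V$ and differentiate. This shows that all derivatives of $V$ are $O(x^\epsilon)$ on $\Sigma$. They are polyhomogeneous there in case (b), and those of $v$ have exponents in $\Lambda$ in case (c).

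Fix $k\ge2$ at least as large as the order of every $\mathcal R_j$. Assume that a solution exists on $\mathcal D_\tau$, with $\Phi(t)$ in every Sobolev space, and that
$$\|V\|_{C^k(\mathcal D_\tau)}\le1.\tag{6}$$
All constants below are independent of $\tau$ and of large $s_0$. Sobolev norms are taken on the half-cylinders $[s_*(t),\infty)\times S$ with the product metric, which are all isometric.

**Step 1: the energy grows at a rate independent of its order.** Normalise the principal coefficients $G^{\alpha\lambda}$ of (3) so that $G^{00}=-1$. With $\Phi_\alpha=E_\alpha V$ and spatial indices $i,j$, the equation becomes
$$\begin{gathered}\partial_tV=\Phi_0,\qquad G^{ij}(\partial_t\Phi_j-E_j\Phi_0)=0,\\ \partial_t\Phi_0-2G^{0i}E_i\Phi_0-G^{ij}E_i\Phi_j=\text{terms of order zero in }\Phi.\end{gathered}$$
Conversely, this system propagates the relations $\Phi_j=E_jV$. It is symmetric hyperbolic, of the form
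$$A^0\partial_t\Phi+A^1\partial_s\Phi+A^BD_B\Phi=L'\Phi+\mathcal R'.\tag{7}$$
Here $L'$ is constant. The terms $A^0-I$, $A^1-\mathring A$, $A^B$ and $\mathcal R'$ are small in $\Phi$, where $\mathring A$ is constant and has norm one. By (4), $\dot s_*A^0-A^1\ge0$, so the energy flux through the lateral boundary has the favourable sign.

Under (6), Moser's inequalities [T, Ch. 13, §3] give, for any $A$ small in $\Phi$,
$$\|A\|_{C^1}+\|\partial_tA\|_{C^0}\le Ce^{-\epsilon t},\qquad\|A\|_{H^N}\le C_Ne^{-\epsilon t}(1+\|\Phi\|_{H^N}).$$
For spatial derivatives $\partial\in\{\partial_s,D\}$ and $|I|\le N$, they also give
$$\|[\partial^I,A]\partial\Phi\|_{L^2}\le C_N\big(\|A\|_{C^1}\|\Phi\|_{H^N}+\|A\|_{H^N}\|\Phi\|_{C^1}\big).$$

Apply $A^0\partial^I(A^0)^{-1}$ to (7) and pair with $\partial^I\Phi$. The operators $\mathring A\partial_s$ and $L'$ commute with $\partial^I$. Curvature terms from commuting the $D$'s carry the small factor $A^B$. So the only bulk term without a factor $e^{-\epsilon t}$ is $\langle L'\partial^I\Phi,\partial^I\Phi\rangle$. Therefore the energy $\mathsf E_N=\sum_{|I|\le N}\int\langle A^0\partial^I\Phi,\partial^I\Phi\rangle$ satisfies
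$$\mathsf E_N'\le(2M+C_Ne^{-\epsilon t})\,\mathsf E_N+C_Ne^{-\epsilon t},\qquad M=\|L'\|.$$
It follows that $\|\Phi(t)\|_{H^N}\le C_Ne^{Mt}$, with $M$ independent of $N$.

**Step 2: interpolation.** By Sobolev embedding and interpolation, for every $N>l$,
$$\|\Phi(t)\|_{C^l}\le C\|\Phi(t)\|_{C^0}^{1-l/N}\|\Phi(t)\|_{C^N}^{l/N}\le C_{l,N}\,e^{Mlt/N}.$$
By (7), time derivatives of $\Phi$ are polynomials in its spatial derivatives, with bounded coefficients. Hence $|j^lV|\le C_{l,\delta}e^{\delta t}$ for every $l$ and every $\delta>0$.

Each derivative of $\mathcal R_j$ is bounded by $x^\epsilon$ times a polynomial in the absolute values of derivatives of $V$. Taking $\delta$ small gives, for every $l$,
$$|j^l\mathcal R_j|\le C_l\,x^\epsilon e^{\epsilon t}=C_l\,e^{-\epsilon s}\le C_l\,e^{-\epsilon s_0}.\tag{8}$$

**Step 3: transport.** Up to a constant, each factor of $P_j$ is $\partial_t\pm\partial_s+2\kappa$ with $\kappa>0$. Its backward characteristics stay in $\mathcal D_\tau$, because $\dot s_*>1$. Integration along them gives
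$$\sup_{\mathcal D_\tau}|f|\le\sup_{t=0}|f|+\frac1{2\kappa}\sup_{\mathcal D_\tau}\big|(\partial_t\pm\partial_s+2\kappa)f\big|.$$
These factors commute with $\partial_t,\partial_s,D$. Apply this inequality factor by factor to (5), for $j=1,\dots,J$ in turn, and use (8). We obtain
$$\|V\|_{C^l(\mathcal D_\tau)}\le C_l\,e^{-\epsilon s_0}\qquad\text{for every }l.\tag{9}$$
For large $s_0$ this improves the bound in (6) to $1/2$.

Quasilinear symmetric hyperbolic systems have unique local $H^\infty$ solutions. These continue as long as they are bounded in $C^1$ and remain in a compact subset of the region of hyperbolicity [T, Ch. 16]. To apply this here, extend $\Phi(\tau)$ to $\mathbb R\times S$ and cut off the small terms outside the domain. The sign of the boundary flux makes the solution in the domain independent of these choices.

A continuity argument now gives a solution on $\mathcal D_\infty$ satisfying (9). ∎

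### Proof of (b) and (c)

**Lemma 5.** *Let $Z$ be $X-\kappa$ or $Y+\kappa$, with $\kappa>0$. Suppose that $Zf\in\mathcal E_N$ and that $f|_\Sigma$ is bounded and polyhomogeneous. Then $f\in\mathcal E_{N'}$ for all $0\le N'<N$.*

*Proof.* In the coordinates $(\zeta,y)$ we have $X=\zeta\partial_\zeta$ and $Y=y\partial_y-\zeta\partial_\zeta$. Decrease $N$ by an arbitrarily small amount so that $N\ne\kappa$, and so that $N-p+\kappa\ne0$ for each term of type (II) in $Zf$. We find a particular solution in $\mathcal E_N$ for each term of $Zf$.

*Type (I).* On $\zeta^py^b$ times polynomials in $\log\zeta$ and $\log y$, the operator $Z$ acts as
$$(p-\kappa)+\partial_{\log\zeta}\qquad\text{or}\qquad(b-p+\kappa)+\partial_{\log y}-\partial_{\log\zeta}.$$
If the constant is nonzero, a finite Neumann series inverts $Z$ without raising any degree. If the constant is zero, then $p>0$, and we solve by integrating in $\log\zeta$. This raises only the degree in $\log\zeta$. In both cases the monomials remain admissible.

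*Type (II).* For $X-\kappa$ the same argument applies. For $Y+\kappa$, seek a solution $\zeta^py^N\sum_{i\le j}c_i(y,\theta)\log^i\zeta$. This requires
$$(y\partial_y+N-p+\kappa)\,c_i=(i+1)\,c_{i+1}+\delta_{ij}\,c,\qquad c_{j+1}=0.$$
These equations have solutions in $\mathcal B$. Integrate from $0$ if $N-p+\kappa>0$, and from $y_0$ otherwise.

*Type (III).* Call the term $F$. For $X-\kappa$ take
$$\int_{\zeta_0}^\zeta(\zeta/\zeta')^\kappa F(\zeta',y)\,\frac{d\zeta'}{\zeta'},$$
with $\zeta_0=0$ if $N>\kappa$ and $\zeta_0=1$ if $N<\kappa$. For $Y+\kappa$ take the integral at fixed $x$,
$$\int_x^y(y'/y)^\kappa F(x,y')\,\frac{dy'}{y'}.$$
Both lie in $x^N\mathcal B$.

After subtracting these particular solutions, what remains of $f$ is $\zeta^\kappa f_*(y,\theta)$ for $X-\kappa$, or $\zeta^\kappa f_*(x,\theta)$ for $Y+\kappa$. Here $f_*$ is its restriction to $\Sigma$. It is a finite sum of admissible monomials with smooth coefficients, plus $O(x^N)$. Both expressions lie in $\mathcal E_N$. ∎

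To prove (b), suppose that $V\in\mathcal E_N$. This holds for $N=0$ by (a). The small arguments of $\mathcal R_j$ then lie in $x^\epsilon\mathcal E_N$. Expand $\Psi$ by Taylor's formula until the remainder lies in $x^{N+\epsilon}\mathcal B$. This gives $\mathcal R_j\in\mathcal E_{N+\epsilon}$.

Apply Lemma 5 to each factor in (5), for $j=1,\dots,J$ in turn. We get $V\in\mathcal E_{N+\epsilon/2}$. By induction, $V\in\mathcal A$.

For (c), we follow the exponents through Lemma 5. The particular solutions contain the same powers as their sources. In a homogeneous solution, the power of $x$ (for $X-\kappa$) or of $y$ (for $Y+\kappa$) is the root of $Z$. Its total degree in $(x,y)$ is that of its restriction to $\Sigma$. This description is unchanged by conjugation with a monomial.

Products and derivatives also preserve exponents in $\Lambda$. So the induction carries the additional statement that the terms of types (I) and (II) in $V_j$, multiplied by $\omega_j$, have exponents in $\Lambda$. ∎

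## 3. The Einstein equations

This section proves Theorem 1(a) and the first assertion of 1(c). Let $\nabla$ be the connection of $g_0$, and put
$$H=g-g_0,\qquad\omega=x^\mu y^\nu.$$

### 3.1 The reference metric

The frame $(\partial_u,\partial_r,e_A)$ is parallel along $\partial_u$ and $\partial_r$, and
$$\nabla_{e_A}\partial_u=0,\qquad\nabla_{e_A}\partial_r=r^{-1}e_A,\qquad\nabla_{e_A}e_B=r^{-1}\delta_{AB}\,\partial_u+D_{e_A}e_B.\tag{10}$$
It is related to the Milne frame by
$$\partial_u=e^s(e_0-e_1),\qquad\partial_r=\tfrac12e^{-s}(e_0+e_1).\tag{11}$$
Since $r=e^{s+t}$, it follows that $\nabla$ acts on Milne components as
$$\nabla=e^{-t}(E+\text{constant}).\tag{12}$$

The metric $g_0$ is a warped product over a flat base, on which $dr$ is null and parallel. Its only curvature is therefore that of $\gamma_0$. In Milne components,
$$e^{2t}\operatorname{Riem}(g_0)=xy\operatorname{Riem}(\gamma_0).\tag{13}$$

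### 3.2 The reduced equations

We use the wave-map gauge $\Upsilon=0$, where
$$\Upsilon_\rho=g^{\alpha\lambda}\big(\nabla_\alpha H_{\lambda\rho}-\tfrac12\nabla_\rho H_{\alpha\lambda}\big).$$
We need two standard facts [CB, Ch. VI].

First, the reduced equation $\operatorname{Ric}(g)=\operatorname{Sym}\nabla^g\Upsilon$ has the form
$$g^{\alpha\lambda}\nabla_\alpha\nabla_\lambda H=Q(\nabla H,\nabla H)+\mathcal C(\operatorname{Riem}(g_0)).\tag{14}$$
Here $Q$ is bilinear and $\mathcal C$ is linear, both formed by contractions with the metrics and their inverses. At $H=0$ the last term equals $2\operatorname{Ric}(g_0)$.

Second, for a solution of (14), $\Upsilon$ satisfies a homogeneous linear wave equation. If the constraints hold and $\Upsilon|_\Sigma=0$, then also $\partial_t\Upsilon|_\Sigma=0$.

On $\Sigma$ we prescribe the Milne components
$$H_{0\alpha}=0,\qquad H_{ij}=h_{ij}-\delta_{ij},\qquad\partial_tH_{ij}=2(K-h)_{ij}.\tag{15}$$
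These induce the data $(h,K)$. The remaining derivatives enter $\Upsilon$ through
$$\Upsilon_0=-\tfrac12\partial_tH_{00}+\cdots,\qquad\Upsilon_i=-\partial_tH_{0i}+\cdots,$$
and we determine them by requiring $\Upsilon|_\Sigma=0$. By (1) and (12), all these Cauchy data are $O(x^a)$. They are polyhomogeneous with exponents in $\Lambda$ if $(h,K)$ is.

Let $k=H-\frac12(\operatorname{tr}_{g_0}H)\,g_0$. For a component $k_\bullet$ in the frame $(\partial_u,\partial_r,e_A)$, let $d$ be the number of $r$-indices minus the number of $u$-indices. Define the unknowns $V_\bullet$ by
$$k_\bullet=\omega_\bullet V_\bullet,\qquad\omega_\bullet=(xy)^{d/2}\omega.$$
By (11), $V$ is a constant invertible linear function of the Milne components of $H/\omega$. Its Cauchy data are $O(x^{a-\mu-\nu})$.

Multiply the Milne components of (14) by $e^{2t}/\omega$, and use (12) and (13).

- The principal coefficients are smooth functions of $\omega V$, equal to $\eta^{\alpha\lambda}$ at $V=0$.
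- The quadratic term is $\omega$ times a quadratic form in $\Phi$, with coefficients smooth in $\omega V$.
- The curvature term is $x^{1-\mu}y^{1-\nu}$ times a smooth function of $(\theta,\omega V)$.

The system therefore has the form (3).

Consider any solution as in the hypothesis of Proposition 4. The lateral boundary of $\mathcal D_\tau$ is spacelike, so every inextendible past-directed causal curve reaches $t=0$. Uniqueness for the wave equation satisfied by $\Upsilon$ gives $\Upsilon=0$. Hence $\operatorname{Ric}(g)=0$ on $\mathcal D_\tau$. It remains to derive (5).

### 3.3 The triangular system

Up to nonlinear terms and curvature terms, (14) and $\Upsilon=0$ read
$$\Box_{g_0}k=0,\qquad\operatorname{div}_{g_0}k=0.$$
After the normalisation above, the omitted terms are small. By (12), so is every term containing $D$.

Omitting the $D$-terms, (10) gives
$$\Box_{g_0}k=\Big(-2\partial_u\partial_r-\frac mr\partial_u\Big)k+r^{-2}\mathcal Nk.$$
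Here $\mathcal N=\sum_AN_A^2$, where $N_A$ is the derivation on tensors induced by
$$\partial_u\mapsto0,\qquad\partial_r\mapsto e_A,\qquad e_B\mapsto\delta_{AB}\partial_u.$$
In particular,
$$(\mathcal Nk)_{ur}=m\,k_{uu},\qquad(\mathcal Nk)_{rA}=(m+2)\,k_{uA},\qquad(\mathcal Nk)_{AB}=2\delta_{AB}\,k_{uu}.$$
In the same way,
$$\begin{aligned}-(\operatorname{div}k)_u&=\partial_uk_{ur}+\big(\partial_r+\tfrac mr\big)k_{uu},\\-(\operatorname{div}k)_A&=\partial_uk_{rA}+\big(\partial_r+\tfrac{m+1}r\big)k_{uA},\\-(\operatorname{div}k)_r&=\partial_uk_{rr}+\big(\partial_r+\tfrac mr\big)k_{ur}+\tfrac1rk_{AA}.\end{aligned}$$

Substitute $\partial_r=-xX$ and $\partial_u=2y^{-1}Y$. Multiply the wave equations by $y/(4x)$ and the divergence equations by $y/2$. The result is
$$(X-\tfrac m2)Yk_{ur}+\tfrac m4\,xy\,k_{uu}\equiv0,\tag{16}$$
$$(X-\tfrac m2)Yk_{rA}+\tfrac{m+2}4\,xy\,k_{uA}\equiv0,\tag{17}$$
$$(X-\tfrac m2)Yk_{AB}+\tfrac12\,xy\,\delta_{AB}k_{uu}\equiv0,\tag{18}$$
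$$Yk_{ur}-\tfrac12\,xy\,(X-m)k_{uu}\equiv0,\tag{19}$$
$$Yk_{rA}-\tfrac12\,xy\,(X-m-1)k_{uA}\equiv0,\tag{20}$$
$$Yk_{rr}-\tfrac12\,xy\,\big((X-m)k_{ur}-k_{AA}\big)\equiv0.\tag{21}$$
In each equation, $\equiv$ means equality up to $\omega_\bullet$ times a small term, where $k_\bullet$ is the first component displayed.

To check the weights in (19)–(21), note that the errors in the Milne components of $\Upsilon$ are $e^{-t}\omega$ times small terms. Since $ye^{-t}=e^{-s}$, formula (11) gives the weights $\omega$, $e^{-s}\omega$ and $e^{-2s}\omega$, as required.

Now apply $X-\frac m2$ to (19) and (20), and subtract the results from (16) and (17). Use the identities
$$\begin{aligned}(X+1-\tfrac m2)(X-m)+\tfrac m2&=(X-\tfrac m2)(X-m+1),\\(X+1-\tfrac m2)(X-m-1)+\tfrac{m+2}2&=(X-\tfrac m2)(X-m).\end{aligned}$$
After division by $xy/2$ we obtain
$$(X-\tfrac m2)(X-m+1)\,k_{uu}\equiv0,\qquad(X-\tfrac m2)(X-m)\,k_{uA}\equiv0.\tag{22}$$

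Equations (18)–(22) form a triangular system in the following order.

| Component | $d$ | Operator |
|---|---|---|
| $k_{uu}$ | $-2$ | $(X-\frac m2)(X-m+1)$ |
| $k_{uA}$ | $-1$ | $(X-\frac m2)(X-m)$ |
| $k_{ur}$ | $0$ | $Y$ |
| $k_{AB}$ | $0$ | $(X-\frac m2)Y$ |
| $k_{rA}$ | $1$ | $Y$ |
| $k_{rr}$ | $2$ | $Y$ |

Passing from $k_\bullet$ to $V_\bullet$ replaces $X$ by $X+\mu+d/2$ and $Y$ by $Y+\nu+d/2$.

The $X$-factors occur only when $d\le0$, and their roots are at least $m/2\ge1>\mu$. They therefore become $X-\kappa$ with $\kappa>0$. The $Y$-factors occur only when $d\ge0$, so they become $Y+\kappa$ with $\kappa>0$. This is (5), and Proposition 4(a) proves Theorem 1(a).

The roots in the table lie in $\Lambda$. When the equations are written for the components $k_\bullet$ and expanded about $g_0$, their coefficients involve only integer powers of $x$ and $y$. Proposition 4(b) and (c), with $v_\bullet=k_\bullet$, prove the first assertion of Theorem 1(c). ∎

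## 4. Bondi coordinates

We now prove Theorem 1(b) and the rest of 1(c). Restrict $y$ to a compact subinterval of $(0,y_0)$ and take $x$ small. In the coframe
$$(x^{-1/2}dx,\ \ x^{1/2}dy,\ \ d\theta),\tag{23}$$
the components of $x^2g-(dx\,dy+\gamma_0)$ are $O(x^\mu)$.

**Null geodesics from infinity.** A covector $\xi\,dx/x+p\,dy+q\cdot d\theta$ is null when
$$4\xi p+x|q|^2+B(\xi,p,x^{1/2}q)=0,$$
where $B$ is a quadratic form with $O(x^\mu)$ coefficients. For $(p,q)$ near $(1,0)$ there is a unique small root $\xi=-\mathcal H(x,y,\theta,p,q)$. It is homogeneous of degree one in $(p,q)$, and
$$\mathcal H=O(x^\mu),\qquad\partial_q\mathcal H=\frac{x\,q^\sharp}{2p}+O(x^{\mu+1/2}).\tag{24}$$

Consider Hamilton's equations
$$x\frac d{dx}(y,\theta)=\partial_{(p,q)}\mathcal H,\qquad x\frac d{dx}(p,q)=-\partial_{(y,\theta)}\mathcal H,$$
with $(y,\theta,p,q)\to(\hat y,\hat\theta,1,0)$ as $x\to0$. The vector field and all its derivatives are $O(x^\mu)$, so they are integrable against $dx/x$. Picard iteration from $x=0$ gives a unique solution, smooth in $(\hat y,\hat\theta)$. By uniqueness it does not depend on the chart or on the chosen interval.

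The solution differs from its limit by $O(x^\mu)$. Inserting $q=O(x^\mu)$ in (24) improves the estimate for $\theta$:
$$y-\hat y=O(x^\mu),\qquad\theta-\hat\theta=O(x^{\mu+1/2}).\tag{25}$$
Thus $(x,\hat y,\hat\theta)$ are coordinates for small $x$.

Express the one-form $-\mathcal H\,dx/x+p\,dy+q\cdot d\theta$ in these coordinates. Its $dx$-component vanishes by Euler's identity. Its other components are independent of $x$, by Hamilton's equations and Euler's identity. Letting $x\to0$ shows that the form equals $d\hat y$.

So $d\hat y$ is null. The curves of constant $(\hat y,\hat\theta)$ are its characteristics, and hence are tangent to the gradient of $\hat y$. Consequently $g_{xx}=g_{xA}=0$ in the new coordinates.

**The luminosity coordinate.** Define $\hat x$ by $\det(\hat x^2g_{AB})=\det\gamma_0$. By (25), the change to $(x,\hat y,\hat\theta)$ alters the coframe (23) by a matrix $I+O(x^\mu)$. Hence
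$$\hat x=x\,(1+O(x^\mu)).$$
Replacing $x$ by $\hat x$ alters the coframe by another matrix $I+O(x^\mu)$. It preserves $g_{AB}$ and the conditions $g_{xx}=g_{xA}=0$.

This gives the form (2). Reading off components in the hatted version of (23) gives the stated bounds. At $\hat x=0$ the metric (2) equals $d\hat x\,d\hat y+\gamma_0$, which proves (b).

**Expansions.** Suppose that $g$ is polyhomogeneous with exponents in $\Lambda$. By Taylor's formula, so are $\mathcal H$ and each Picard iterate. The $j$-th iterate differs from the solution by $O(x^{j\mu})$, so the solution has the same property.

The same argument applies to the iteration that inverts $x\mapsto\hat x$. Substituting these coordinate changes into $g$ and using Taylor's formula again completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Here $a=1$ and $\omega=x^{3/4}y^{1/8}$. We may assume that $\epsilon\le1/4$. A superscript $\circ$ denotes the trace-free part on $TS$. Put
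$$\psi=x^{-1}H^\circ=x^{-1}k^\circ,$$
using Milne components.

The errors in (18) are of three kinds: nonlinear terms of size $O(\omega^2)$, terms of size $O(e^{-s}\omega)$, and the curvature term at $H=0$. Both $\omega^2/x$ and $e^{-s}\omega/x$ are $O((xy)^{1/4})$. The trace-free part of (18) therefore gives
$$Y\big(X+1-\tfrac m2\big)\psi=\tfrac12\,y\operatorname{Ric}(\gamma_0)^\circ+O((xy)^{1/4}).\tag{26}$$
By (15) and $X=-\frac12(\partial_t+\partial_s)$, on $\Sigma$ we have
$$\psi=h_1^\circ+O(x^\epsilon),\qquad X\psi=-K_1^\circ-\tfrac12h_1^\circ+O(x^\epsilon)=-\sigma+O(x^\epsilon).$$
Integrating (26) in $y$ from $\Sigma$ gives
$$\big(X+1-\tfrac m2\big)\psi=-\sigma+\big(1-\tfrac m2\big)h_1^\circ+\tfrac12\,y\operatorname{Ric}(\gamma_0)^\circ+O(x^\epsilon).$$

If $m=2$, then $\operatorname{Ric}(\gamma_0)^\circ=0$, and integration in $x$ yields
$$\psi=\sigma\log(y/x)+C(y,\theta)+O(x^\epsilon),\qquad C=h_1^\circ+O(y^\epsilon).$$
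If $m\ge3$, the root $m/2-1$ exceeds $\epsilon$, and integration yields
$$\psi=C(y,\theta)+O(\zeta^\epsilon).$$

By (25) with $\mu=3/4$, the angular block of $x^2g$ in the new coordinates is $\gamma_0+H_{AB}+O(x^{5/4})$. Normalising its determinant gives
$$\gamma=\gamma_0+H^\circ+O(x^{5/4}).$$
Replacing the arguments of $H^\circ$ by the hatted ones changes it by $O(x^{3/2})$. This proves the expansion of $\gamma$.

Theorem 1(b) gives $U=O(\hat x^{5/4})$ and $W=O(\hat x^{7/4})$. The Raychaudhuri equation $\operatorname{Ric}(\partial_{\hat x},\partial_{\hat x})=0$ for the form (2) reads
$$\hat x\partial_{\hat x}\beta=-\frac1{8m}\,|\hat x\partial_{\hat x}\gamma|_\gamma^2.$$
Since $\beta\to0$, we get $\beta=O(\hat x^{3/2})$.

Finally, terms that are $O(\hat x^{1+\epsilon})$ extend as $C^1$ functions, whereas $\hat x\log\hat x$ does not. ∎

## 6. Proof of Theorem 3

Let $\gamma_0$ be one quarter of the round metric. The Minkowski metric is $x^{-2}(dx\,dy+(1-xy)^2\gamma_0)$, and
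$$\frac yx\,\Box=4\big(X-\tfrac m2\big)Y-\frac{2m\,xy}{1-xy}(X+Y)+\frac{xy}{(1-xy)^2}\Delta_{\gamma_0}.\tag{27}$$
The field $X+Y$ is tangent to $\Sigma$. On $\Sigma$,
$$(1+x^2)Y=x\partial_T+x^2(X+Y).\tag{28}$$
So the hypotheses give $v,\partial_tv=O(x^a)$ on $\Sigma$.

**(a)** Put $v=\omega V$ with $\omega=x^\mu y^\nu$, where
$$0<\mu<m/2,\qquad\nu>0,\qquad\mu+\nu<a.$$

In case (i), also choose $\mu>1/(\ell-1)$. Write $F(v)=v^\ell F_1(v)$. The nonlinearity in the equation for $V$ is
$$yx^{-1}\omega^{\ell-1}\,V^\ell F_1(\omega V),$$
which is small in $\Phi$.

In case (ii), $v$ is a section of the pullback by $f_0$ of the tangent bundle of the target. By the chain rule, the wave map equation is
$$\Box v=Q_2(\theta,v)(\nabla^\alpha v,\nabla_\alpha v)+R^{-2}\big(Q_1(\theta,v)Dv+Q_0(\theta,v)\big).$$
The $Q_i$ are smooth near $v=0$, and $Q_0=Q_1=0$ if $f_0$ is constant. After multiplication by $y/(x\omega)$, the three terms carry the factors $\omega$, $e^{-s}$ and $xy/\omega$, and involve $V$ only through $\Phi$. They are small in $\Phi$, provided we take $\mu,\nu<1$ when $f_0$ is not constant.

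In both cases the equation has the form (3). By (27), it can also be written as
$$\big(X-\tfrac m2+\mu\big)(Y+\nu)V=\text{a small term},$$
which is (5). The roots for $v$ are $m/2$ and $0$, and the coefficients of the equation for $v$ have integer exponents. Proposition 4 proves (a).

**(b)** Take $\mu$ close to $m/2$ and put $\psi=x^{-m/2}v$. The nonlinear term in the equation for $\psi$ is $O(x^{\ell\mu-1-m/2}y)$ in case (i), and $O(x^{2\mu-m/2}y^{2\nu})$ in case (ii). Hence (27) gives
$$YX\psi=O((xy)^\delta)\qquad\text{for some }\delta>0.$$

On $\Sigma$, the function $\psi$ is bounded and polyhomogeneous. So $(X+Y)\psi=O(x^\delta)$ there, after decreasing $\delta$. By (28), $Y\psi=O(x^\delta)$ on $\Sigma$ as well, and therefore so is $X\psi$.

Integration in $y$ gives $X\psi=O(x^\delta)$ on $\mathcal U$. Integration in $x$ then gives $\psi\in\mathcal B$.

**(c)** Let $n=3$, $0<a<1/(\ell-1)$ and $F(v)=-v^\ell$. Put $z=T+R$. Take the Cauchy data of the free wave $v=z^{1-a}/R$. They are polyhomogeneous and have the required decay.

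Suppose that a $C^2$ solution exists on some $\mathcal U$. It is radial by uniqueness, and $\phi=Rv$ satisfies
$$\phi(y,z)=z^{1-a}+\frac14\iint R^{1-\ell}\phi^\ell\,dy'\,dz',$$
where the integral is over the backward characteristic triangle. By continuity, $\phi\ge z^{1-a}>0$.

For large $Z$, rescale the rectangle $[y_0/2,y_0]\times[Z,2Z]$ to the unit square, with coordinates $(\xi,\eta)$. On it $R\le Z$. So $\chi=Z^{a-1}\phi\ge1$ satisfies
$$\chi\ge1+\lambda\int_0^\xi\!\!\int_0^\eta\chi^2,\qquad\lambda=\frac{y_0}8\,Z^{1-a(\ell-1)}.$$
Choose $Z$ so large that $\lambda\ge6$.

The function $\chi_0=(1-\xi\eta)^{-2}$ equals $1$ on the axes and satisfies $\partial_\xi\partial_\eta\chi_0\le6\chi_0^2$. Gronwall's inequality applied to $(\chi_0-\chi)_+$ gives $\chi\ge\chi_0$ on $[0,1)^2$. This contradicts the continuity of $\chi$ at $(1,1)$. ∎
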